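\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}

\title{The Asymptotic Measure of the Largest Product-Free Set in $\SO(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set in a group is \emph{product-free} if it contains no three elements with $xy=z$. Ellis, Kindler, Lifshitz and Minzer bounded the measure of product-free sets in compact connected Lie groups; for $\SO(n)$ their bound is $\exp(-cn^{1/3})$. We determine the answer for $\SO(n)$ up to a factor $1+o(1)$. It is
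\[
(1+O(n^{-c}))\sqrt{\tfrac{8}{3\pi n}}\,\left(\tfrac34\right)^{n/2},
\]
so the real form of a construction of Gowers is asymptotically optimal. We also find the asymptotically exact threshold on $\mu(A)\mu(B)\mu(C)$ that forces $ABC=\SO(n)$, and we show that every nearly extremal product-free set is concentrated near a copy of Gowers' example.

The proof combines bi-invariant differential operators of high order, logarithmic potential theory, and a three-term recurrence for non-Abelian Fourier coefficients.
\end{abstract}

\section{Introduction}

Call a subset $A$ of a group \emph{product-free} if no product of two elements of $A$ lies in $A$. Babai and S\'os \cite{BS} asked whether every finite group has a product-free subset of density bounded away from zero. Gowers \cite{Gow} answered this in the negative: if all nontrivial irreducible representations have dimension at least $D$, then the density is at most $D^{-1/3}$.

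For a compact group $G$ with Haar probability measure $\mu$, let $\alpha(G)$ be the supremum of $\mu(A)$ over measurable product-free sets. Gowers asked whether $\alpha(\SU(n))$ is exponentially small. His example was the set of matrices that move a fixed unit vector through an angle larger than $2\pi/3$. Ellis, Kindler, Lifshitz and Minzer \cite[Theorems 1.1 and 1.2]{EKLM} proved that $\alpha(G)\le\exp(-cn^{1/3})$ for every compact connected Lie group, where $n$ is the least dimension of a nontrivial representation of the universal cover. They deduced this from product mixing, which fails for smaller sets. To our knowledge theirs is the best published bound.

We treat $G=\SO(n)$, the group for which the arguments of \cite{EKLM} are mainly written. Here Gowers' example is the \emph{cap}
\[
\mathcal C_e=\{g\in\SO(n):\langle e,ge\rangle<-1/2\},\qquad e\in S^{n-1}.
\]
If $g,h\in\mathcal C_e$, then $he$ and $g^{-1}e$ both make an angle less than $\pi/3$ with $-e$, so $\langle e,ghe\rangle>-1/2$. Thus $\mathcal C_e=\mathcal C_e^{-1}$ is product-free. Its measure is
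\begin{equation}\label{eq:sigma}
\sigma=\sigma_n=(1+O(1/n))\sqrt{\frac{8}{3\pi n}}\left(\frac34\right)^{n/2}.
\end{equation}
We prove that this is asymptotically the truth, including the constant in front.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[
\sigma_n\le\alpha(\SO(n))\le(1+n^{-c})\,\sigma_n .
\]
\end{theorem}

The upper bound follows by applying the next theorem to $A,A,A^{-1}$.

\begin{theorem}\label{thm:three}
There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$. If $A,B,C\subseteq\SO(n)$ are measurable and $\mu(A)\mu(B)\mu(C)>(1+n^{-c})\sigma_n^3$, then $ABC=\SO(n)$.
\end{theorem}

This is asymptotically sharp, since $1\notin\mathcal C_e^3$. On the way we obtain a structural result.

\begin{theorem}\label{thm:structure}
If $A\subseteq\SO(n)$ is measurable and product-free, and $\mu(A)\ge n^{-1/6}\sigma_n$, then there is a unit vector $e$ with
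$\E_{g\in A}(\langle e,ge\rangle+\tfrac12)^2=O(n^{-1/18})$.
\end{theorem}

\subsection{Related work, and what remains open}

For the alternating groups of large degree, the largest product-free sets were found by Keevash, Lifshitz and Minzer \cite{KLM}. In a fixed compact Lie group, Machado \cite{Mac} proved asymptotically sharp lower bounds on $\mu(A^2)$ as $\mu(A)\to0$. That regime concerns much smaller sets than ours.

We do not prove that $\alpha(\SO(n))$ is exactly $\sigma_n$, although we expect this for large $n$. Nor do we prove the analogous asymptotic formula for $\SU(n)$. Our argument uses the fact that, at high frequency, the smallest representations of $\SO(n)$ are the harmonics of the sphere on which the example lives. The representations $\mathrm{Sym}^k\mathbb C^n$ of $\SU(n)$ are much smaller than the spaces of harmonics on $S^{2n-1}$.

\subsection{Ideas and techniques}

\subsubsection*{Differentiating the count of solutions}
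Gowers expands the number of solutions of $g_1g_2g_3=1$ in a Fourier series, and gains a factor $d^{-1/2}$ from each representation of dimension $d$. If three compact sets have no solution, then their convolution vanishes near the identity, and so do all its derivatives. We may therefore insert a polynomial weight in Gowers' expansion. As in Delsarte's linear programming method \cite{Del}, the problem becomes one of choosing a polynomial.

\subsubsection*{Potential theory and Capelli products}
We first construct a polynomial in one variable, the degree of a spherical harmonic. It is adapted to the given sets through an outer function, in the spirit of Szeg\H o \cite{Sze}. Its zeros come from discretizing a logarithmic potential, a standard technique of weighted approximation \cite{Tot}. We extend it to all representations by a product of Capelli type (compare \cite{OO}), which has to be truncated to control its growth.

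\subsubsection*{Resonance}
These tools alone lose a constant factor. To remove the loss, we first show that large sets with no solution lie near caps. Their Fourier coefficients then satisfy an approximate three-term recurrence, and split into waves travelling in two opposite directions. Only one direction resonates with each half of our polynomial, and it carries at most half of the $L^2$-mass. This gives the sharp constant.

\section{Preliminaries: Fourier analysis on $\SO(n)$}

Throughout, $G=\SO(n)$ and $n$ is sufficiently large. The letters $c,C$ denote positive absolute constants, which may change from line to line. The norm $\|\cdot\|$ of an operator is the Hilbert--Schmidt norm.

Put $m=\lfloor n/2\rfloor$, $\rho_i=n/2-i$ and $\rho=\rho_1$. The irreducible representations $\pi_\lambda$ of $G$ are indexed by integer highest weights $\lambda=(\lambda_1,\dots,\lambda_m)$. For even $n$ the entry $\lambda_m$ may be negative. Our polynomials and dimensions depend only on $|\lambda_m|$, so in estimates we regard $\lambda$ as a partition. Write $l_i=\lambda_i+\rho_i$. We use the theorems of Weyl and Harish-Chandra in the following form; see \cite{Kna}.

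\begin{fact}\label{fact:weyl}
The dimension of $\pi_\lambda$ is
\[
d_\lambda=\prod_{i<j}\frac{l_i-l_j}{\rho_i-\rho_j}\cdot\frac{l_i+l_j}{\rho_i+\rho_j},
\]
multiplied by $\prod_i l_i/\rho_i$ if $n$ is odd. For every symmetric polynomial $Q(\lambda)$ in $l_1^2,\dots,l_m^2$, there is a bi-invariant differential operator on $G$ that multiplies the matrix coefficients of each $\pi_\lambda$ by $Q(\lambda)$.
\end{fact}

We write $k$ for the one-row weight $(k,0,\dots,0)$. It corresponds to the space $H_k$ of spherical harmonics of degree $k$, of dimension
\begin{equation}\label{eq:dk}
d_k=\frac{k+\rho}{\rho}\prod_{j=1}^{n-3}\frac{k+j}{j}.
\end{equation}
We use \eqref{eq:dk} to define $d_k$ for real $k\ge0$.

A \emph{free triple} consists of compact sets $A_1,A_2,A_3\subseteq G$ of measures $\alpha_i>0$ with $1\notin A_1A_2A_3$. For such a triple put $\Pi=\alpha_1\alpha_2\alpha_3$ and
\[
F_i(\lambda)=\sqrt{\alpha_id_\lambda}\;\E_{g\in A_i}\pi_\lambda(g),\qquad t_\lambda=\tr\big(F_1(\lambda)F_2(\lambda)F_3(\lambda)\big).
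\]
Plancherel's theorem gives $\sum_\lambda\|F_i(\lambda)\|^2=1$. Hence $\sum_\lambda|t_\lambda|\le1$. Also $t_0=\sqrt\Pi$.

\begin{lemma}\label{lem:identity}
Let $Q$ be a symmetric polynomial in the $l_i^2$ with $\sup_\lambda|Q(\lambda)|/\sqrt{d_\lambda}<\infty$. Then every free triple satisfies
$\sum_\lambda Q(\lambda)d_\lambda^{-1/2}t_\lambda=0$.
\end{lemma}

\begin{proof}
The function $\Theta=\Pi^{-1/2}\,1_{A_1}*1_{A_2}*1_{A_3}$ has Fourier series
\[
\sum_\lambda d_\lambda^{-1/2}\tr\big(F_1(\lambda)F_2(\lambda)F_3(\lambda)\pi_\lambda(g)^{-1}\big).
\]
It is supported on the compact set $A_1A_2A_3$. Apply the operator of Fact~\ref{fact:weyl} to $\Theta$ in the sense of distributions. The result vanishes near $1$, and its Fourier series converges absolutely and uniformly. Evaluate this series at $1$.
\end{proof}

\section{Test polynomials}

Fix $\delta=n^{-1/10000}$ and $s=\delta^{-1/2}$. Choose an integer $K$ such that, with
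\[
L=\rho+K+\tfrac12,\qquad r=\arcsin(\rho/L),\qquad \kappa=3r-\pi,
\]
we have $n^{-3/4}\le\kappa\le2n^{-3/4}$. Then $K/n\to1/\sqrt3-1/2=0.0773\ldots$. Put $a=L\cos r=\rho\cot r$.

Let $E(k)=k(k+2\rho)$ be the Laplace eigenvalue of $H_k$. For a polynomial $q=q(E)$ we abbreviate $q(E(k))$ to $q[k]$. For real $k\ge K+1$, with $l=k+\rho$, put
\[
u_k=\frac{\sqrt{l^2-L^2}}{a},\qquad \varphi_k=\arctan\Big(\sqrt{1-L^2/l^2}\,\tan r\Big).
\]
Then
\begin{equation}\label{eq:cos}
E(k)=a^2(1+u_k^2),\qquad \sqrt{1-\rho^2/l^2}\,\cos\varphi_k=\cos r .
\end{equation}
Let $J$ be the interval of integers $k>K$ with $\delta\le u_k\le1/\delta$, and let $J'$ be the subinterval where $2\delta\le u_k\le1/(2\delta)$. For $k\in J$ the definitions give
\begin{equation}\label{eq:bulk}
\frac cn\le\frac{du_k}{dk}\le\frac{C}{\delta n},\qquad
\Big|\frac{d\varphi_k}{dk}\Big|\le\frac C{\delta n},\qquad
c\delta\le\varphi_k\le\frac\pi3-c\delta^2,\qquad k-K\ge c\delta^2n.
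\end{equation}
Finally, put
\[
B(E)=\prod_{j=1}^K\Big(1-\frac{E}{E(j)}\Big),\qquad D_k=\sqrt{d_k}\,\min(1,n^2/k)^{s/2}.
\]

\begin{definition}
A \emph{test polynomial} is a product $q=BR$, where $R(0)=1$, $\deg R\le n$, all zeros of $R$ lie in $[a^2,\infty)$, and
\begin{align}
|q[k]|&\le\sigma^{7/5}D_k&&\text{for all real }k\ge K+1,\label{eq:T1}\\
|q[k]|&\le n^{0.51}\sigma^{3/2}\sqrt{d_k}&&\text{for all integers }k>K.\label{eq:T2}
\end{align}
Its \emph{companion} $q^*$ is obtained by replacing the factor $1-E/E(1)$ with $E/E(1)$.
\end{definition}

The next two lemmas are proved in Sections~\ref{sec:construct} and~\ref{sec:extend}. The first supplies a test polynomial that is small wherever a prescribed weight $p$ is large.

\begin{lemma}\label{lem:construct}
Let $p:\mathbb Z\to[0,\infty)$ be supported on $J$, with $\sum_kp_k\le1$. There are a test polynomial $q$, a number $0<\gamma\le1+O(\sqrt\delta)$ and complex numbers $(\xi_k)_{k\in J}$ such that
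\[
(-1)^kq[k]=\gamma\,(2\sigma)^{3/2}\sqrt{d_k}\,\big(\operatorname{Re}\xi_k+O(\delta^{14}|\xi_k|)\big)\qquad(k\in J),
\]
and $|q[k]|\le n^{-1}\sigma^{3/2}\sqrt{d_k}$ for all integers $k>K$ outside $J'$. Moreover, on $J$:
\begin{enumerate}
\item[(i)] $|\xi_k|\le\delta^{-2}\sqrt n$ and $|\xi_k|^2p_k\le C\delta^{-20}$;
\item[(ii)] $\xi_{k+1}=(1+O(\delta^{19}))\,e^{-3i\varphi_k}\xi_k$;
\item[(iii)] $|\xi_k|^2\min\{p_j:|j-k|\le\delta^{-22}\}\le1+O(\delta)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:extend}
Let $P$ be a test polynomial or its companion. There is a symmetric polynomial $Q$ in the $l_i^2$ such that $|Q(k)-P[k]|\le\sigma^2\sqrt{d_k}$ for all integers $k\ge0$, and
$|Q(\lambda)|\le Cn^{-0.49}\sigma^{3/2}\sqrt{d_\lambda}$
whenever $\lambda$ has more than one row.
\end{lemma}

Lemmas~\ref{lem:identity} and~\ref{lem:extend} have the following immediate consequence.

\begin{corollary}\label{cor:identity}
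If $P$ is a test polynomial or its companion, then every free triple satisfies
\[
\sum_{k\ge0}P[k]\,d_k^{-1/2}t_k=O(n^{-0.49}\sigma^{3/2}).
\]
\end{corollary}

\section{Large free triples lie near caps}

In this section $(A_1,A_2,A_3)$ is a free triple with $\Pi\ge\frac12n^{-1/2}\sigma^3$, and $M_i=\E_{g\in A_i}g$ is the barycentre of $A_i$.

\begin{lemma}\label{lem:trace}
We have $\tr(M_1M_2M_3)=-\frac18+O(n^{-1/5})$.
\end{lemma}

\begin{proof}
Take $q$ from Lemma~\ref{lem:construct} with $p=0$, and add the identities of Corollary~\ref{cor:identity} for $q$ and $q^*$. The polynomial $q+q^*=q/(1-E/E(1))$ equals $1$ at $k=0$, vanishes for $2\le k\le K$, and is $O(|q[k]|/n)$ for $k>K$. Also $d_1^{-1/2}t_1=n\sqrt\Pi\,\tr(M_1M_2M_3)$. By \eqref{eq:T2},
\[
1+n\,q^*[1]\,\tr(M_1M_2M_3)=O(n^{-0.49}\sigma^{3/2}\Pi^{-1/2})=O(n^{-1/5}).
\]
The number $nq^*[1]$ does not depend on the triple, so we may evaluate it on an example. Take each $A_i$ to be $\{g:\langle e,ge\rangle\le-\frac12-n^{-3}\}$. Then $M_i=-(\frac12+O(1/n))ee^{T}$, whence $nq^*[1]=8+O(n^{-1/5})$.
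\end{proof}

A large barycentre forces a set to be small. Put $\psi(x)=-\log(1-x^2)$ and $h=\lfloor n^{1/3}\rfloor$.

\begin{lemma}\label{lem:entropy}
Let $A\subseteq G$ have measure $\alpha\ge e^{-n}$. Let its barycentre $M$ have singular values $s_1\ge s_2\ge\cdots$, and let $u,v$ be unit vectors with $Mv=s_1u$. Then $\sum_js_j^2=O(1)$, and both
\[
\sum_{j\le h}\psi(s_j)\qquad\text{and}\qquad\psi(s_1)+\operatorname{Var}_{g\in A}\langle u,gv\rangle
\]
are at most $\frac2n\log(1/\alpha)+O(n^{-1/4})$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $\E_A\phi\le\log(1/\alpha)+\log\E_Ge^{\phi}$ for every real function $\phi$. We use two standard facts about Haar measure \cite{Eat,Mec}. First, $\log\E_Ge^{\langle W,g\rangle}\le C\|W\|^2/n$ for every real matrix $W$. Taking $W=nM/\|M\|$ shows that $\|M\|=O(1)$.

Second, for $j\le h$, the top left $j\times j$ corner $X$ of $g$ has density proportional to $\det(1-X^TX)^{(n-2j-1)/2}$ on the set of contractions. The normalizing constant is $n^{O(j^2)}$, as one sees by considering matrices with entries of size $n^{-2}$. Taking $\phi=-\frac{n-2j-1}{2}\log\det(1-X^TX)$ yields
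\[
\E_A\big[-\log\det(1-X^TX)\big]\le\tfrac2n\log(1/\alpha)+O(n^{-1/4}).
\]
By invariance, we may form the corner using the first $j$ left and right singular vectors of $M$. The function $-\log\det(1-X^TX)$ is convex, so $j=h$ gives the first bound. The second follows from $j=1$ and $\psi''\ge2$.
\end{proof}

\begin{lemma}\label{lem:near}
There are unit vectors $e_1,e_2,e_3$ such that, with $e_4=e_1$,
\[
\E_{g\in A_i}\big(\langle e_i,ge_{i+1}\rangle+\tfrac12\big)^2=O(n^{-1/18})\qquad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
Put $\eta=n^{-1/6}$. Let $s_{ij}$ be the singular values of $M_i$, let $u_i,v_i$ be top singular vectors, and put $\bar s_j=(s_{1j}s_{2j}s_{3j})^{1/3}$. The function $x\mapsto\psi(e^x)$ has positive second derivative. By Lemma~\ref{lem:entropy} and \eqref{eq:sigma},
\begin{equation}\label{eq:budget}
\sum_{j\le h}\psi(\bar s_j)\le\frac13\sum_i\sum_{j\le h}\psi(s_{ij})\le\psi(\tfrac12)+O(\eta),\qquad\sum_{j>h}s_{ij}^3=O(\eta).
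\end{equation}
In particular $\bar s_1\le\frac12+O(\eta)$. The function $x^3/\psi(x)$ has positive derivative on $(0,0.55]$. Horn's singular value inequality and Lemma~\ref{lem:trace} therefore give
\[
\tfrac18-O(\eta)\le|\tr(M_1M_2M_3)|\le\sum_j\bar s_j^3\le\frac{\bar s_1^3}{\psi(\bar s_1)}\,\psi(\tfrac12)+O(\eta),
\]
which forces $\bar s_1=\frac12+O(\eta)$.

Thus $j=1$ uses all but $O(\eta)$ of the bound in \eqref{eq:budget}. It follows that $s_{i1}=\frac12+O(\sqrt\eta)$ and $\sum_{j\ge2}s_{ij}^3=O(\eta)$. Summing the last bound of Lemma~\ref{lem:entropy} over $i$ also gives $\operatorname{Var}_{A_i}\langle u_i,gv_i\rangle=O(\eta)$. Hence
\begin{equation}\label{eq:var}
\E_{g\in A_i}\big(\langle u_i,gv_i\rangle-\tfrac12\big)^2=O(\eta).
\end{equation}
The Schatten $3$-norm of $M_i-\frac12u_iv_i^T$ is $O(\eta^{1/3})$. By H\"older's inequality and Lemma~\ref{lem:trace},
\begin{equation}\label{eq:cycle}
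\langle v_1,u_2\rangle\langle v_2,u_3\rangle\langle v_3,u_1\rangle=-1+O(\eta^{1/3}).
\end{equation}
After changing the signs of some pairs $(u_i,v_i)$, all three factors are negative. Then $|v_i+u_{i+1}|^2=O(\eta^{1/3})$, and we take $e_i=u_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Replace $A$ by a compact subset of relative measure at least $1-1/n$. Apply the preceding proof to $A,A,A^{-1}$, with singular vectors $(u,v),(u,v),(v,u)$. Now \eqref{eq:cycle} says that $\langle u,v\rangle=-1+O(n^{-1/18})$, and \eqref{eq:var} gives the theorem with $e=u$.
\end{proof}

\section{The sharp constant: Proof of Theorem~\ref{thm:three}}

By translation and inner regularity, it is enough to show that every free triple satisfies
\begin{equation}\label{eq:goal}
\sqrt\Pi\le(1+O(\sqrt\delta))\,\sigma^{3/2}.
\end{equation}
We may assume that $\Pi\ge\sigma^3$. Replacing $A_i$ by $g_i^{-1}A_ig_{i+1}$, where $g_4=g_1$, preserves freeness. So we may also assume that all three vectors in Lemma~\ref{lem:near} equal the first basis vector $e$. Write $z(g)=\langle e,ge\rangle$.

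\subsection{A three-term recurrence}

We work with real spherical harmonics. Separation of variables identifies $H_k$ isometrically with the sum of the harmonics of degrees $\ell\le k$ in $\mathcal H=L^2(S^{n-2})$. Thus all the $F_i(k)$ are real operators on the same space $\mathcal H$.

Let $X_k:H_k\to H_{k+1}$ be multiplication by $x_1$ followed by orthogonal projection. By the recurrence for orthonormal Gegenbauer polynomials \cite{Sze}, $X_k$ is the diagonal operator that acts in degree $\ell$ by
\[
\beta_{k,\ell}=\sqrt{\frac{(k-\ell+1)_+\,(k+\ell+2\rho)}{4(k+\rho)(k+\rho+1)}} .
\]
Put $\beta_k=\beta_{k,0}$. For $k,k'>K$, this formula and \eqref{eq:cos} give
\begin{equation}\label{eq:beta}
0\le X_k\le\beta_k,\qquad\|X_k-X_{k'}\|_{\rm op}^2\le\frac{C|k-k'|}n,\qquad4\beta_k\cos\varphi_k=1+O(n^{-3/4}).
\end{equation}

\begin{lemma}\label{lem:recurrence}
For $F=F_1,F_2,F_3$ we have
\[
\sum_{k\in J}\Big\|\frac{X_kF(k+1)X_k}{\beta_k}+\frac{X_{k-1}F(k-1)X_{k-1}}{\beta_{k-1}}+\frac{F(k)}2\Big\|^2=O(n^{-1/18}).
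\]
\end{lemma}

\begin{proof}
We have $\mathbb R^n\otimes H_k\cong H_{k+1}\oplus H_{k-1}\oplus\pi_{(k,1)}$, and $z(g)\pi_k(g)$ is the compression of $g\otimes\pi_k(g)$ to $e\otimes H_k$.

Let $U_\pm:\mathbb R^n\otimes H_k\to H_{k\pm1}$ send $v\otimes\phi$ to the projection of $\langle v,x\rangle\phi(x)$. By Schur's lemma, $U_\pm U_\pm^*$ is scalar. If $Z_k$ is the reproducing kernel of $H_k$, then
\[
\tr U_+U_+^*=\iint Z_k(x,y)Z_{k+1}(x,y)\langle x,y\rangle\,dx\,dy=\beta_k\sqrt{d_kd_{k+1}},
\]
and likewise $\tr U_-U_-^*=\beta_{k-1}\sqrt{d_kd_{k-1}}$. Therefore, for some contraction $Y_k$,
\[
\sqrt{d_k}\,z\pi_k=\frac{\sqrt{d_{k+1}}}{\beta_k}X_k\pi_{k+1}X_k+\frac{\sqrt{d_{k-1}}}{\beta_{k-1}}X_{k-1}\pi_{k-1}X_{k-1}+\sqrt{d_k}\,Y_k^*\pi_{(k,1)}Y_k .
\]
Average this over $A_i$ and multiply by $\sqrt{\alpha_i}$. Since $d_{(k,1)}=nd_k-d_{k+1}-d_{k-1}\ge nd_k/2$ for $k>K$, the squared norms of the last terms sum to $O(1/n)$. Finally, by Plancherel's theorem and Lemma~\ref{lem:near},
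\[
\sum_k\alpha_id_k\big\|\E_{A_i}(z+\tfrac12)\pi_k\big\|^2\le\E_{A_i}(z+\tfrac12)^2=O(n^{-1/18}).\qedhere
\]
\end{proof}

\subsection{Splitting into waves}

Partition $\mathbb Z$ into intervals of length $\lfloor\sqrt n\rfloor$. By averaging over shifts, we can arrange that the integers $k\ge0$ within $2n^{1/4}$ of an endpoint contribute $O(n^{-1/4})$ to $\sum_{i,k}\|F_i(k)\|^2$. A \emph{block} is an interval of the partition that meets $J'$. All blocks lie in $J$.

Fix a block $I$, and let $X,\beta,\varphi$ be the values of $X_k,\beta_k,\varphi_k$ at its first point. On Hilbert--Schmidt operators define
\[
\mathbf b(Y)=\frac{XYX}{\beta^2\cos\varphi}.
\]
This map is self-adjoint, and $0\le\mathbf b\le1/\cos\varphi$. For $k\in\mathbb Z$ put $G_i(k)=(-1)^kF_i(k)1_I(k)$, and write $G_i(k)=\int_{-\pi}^{\pi}\widehat G_i(\omega)e^{i\omega k}\frac{d\omega}{2\pi}$. Let
\[
\epsilon_I^2=\sum_{i,k}\Big\|\mathbf b\,\frac{G_i(k+1)+G_i(k-1)}2-G_i(k)\Big\|^2=\sum_i\int_{-\pi}^\pi\big\|(\mathbf b\cos\omega-1)\widehat G_i(\omega)\big\|^2\frac{d\omega}{2\pi}.
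\]
Lemma~\ref{lem:recurrence}, \eqref{eq:beta} and the choice of the partition give
\begin{equation}\label{eq:eps}
\sum_I\epsilon_I^2=O(n^{-1/18})=O(\delta^{500}).
\end{equation}

Split $G_i=G_i^++G_i^0+G_i^{\rm err}$ by restricting $\widehat G_i$ to the three sets
\[
[\varphi/2,\ \varphi+\delta^3],\qquad[-\varphi-\delta^3,\ \varphi/2),\qquad\{|\omega|>\varphi+\delta^3\}.
\]
Put $x_k=\big(\frac23\sum_i\|G_i^+(k)\|^2\big)^{1/2}$. The dependence on $I$ is suppressed.

\begin{claim}\label{claim:waves}
With sums over all $k\in\mathbb Z$,
\[
\sum_{i,k}\|G_i^{\rm err}(k)\|^2\le C\delta^{-8}\epsilon_I^2,\qquad
\sum_k(x_{k+1}-x_k)^2\le C\delta^{-2}\epsilon_I^2,\qquad
\sum_I\sum_kx_k^2\le1.
\]
\end{claim}

\begin{proof}
If $|\omega|>\varphi+\delta^3$, then $1-\mathbf b\cos\omega\ge c\delta^4$ by \eqref{eq:bulk}. This gives the first bound.

For a number $0\le b\le1/\cos\varphi$, put $\omega_b=\arccos(1/\max(b,1))$. For $\omega\in[\varphi/2,\varphi+\delta^3]$ we have
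\[
|b\cos\omega-1|\ge|\cos\omega-\cos\omega_b|\ge c\delta|\omega-\omega_b|.
\]
By the spectral theorem, the unitary map $\mathbf u=\exp(i\omega_{\mathbf b})$ satisfies
\[
\sum_{i,k}\|G_i^+(k+1)-\mathbf uG_i^+(k)\|^2\le C\delta^{-2}\epsilon_I^2.
\]
The second bound follows from the triangle inequality.

As $G_i$ is real, $\|\widehat G_i(-\omega)\|=\|\widehat G_i(\omega)\|$. So $G_i^+$ carries at most half of the squared $\ell^2$-norm of $G_i$, which gives the third bound.
\end{proof}

\subsection{Only one wave resonates}

For $k$ in a block, use the sequences of that block to define
\[
p_k=(1-\delta)x_k^2+\frac\delta3\sum_i\big(\|G_i^+(k)\|^2+\|G_i^0(k)\|^2+\|G_i^{\rm err}(k)\|^2\big).
\]
Put $p_k=0$ elsewhere. Then $\sum p_k\le1$. Take $q,\gamma,\xi$ from Lemma~\ref{lem:construct}. By property (i),
\begin{equation}\label{eq:amp}
|\xi_k|\,\|G(k)\|\le\delta^{-11}\qquad(k\in I)
\end{equation}
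whenever $G$ is one of the $G_i$ or one of their pieces.

Let $\chi_I:\mathbb Z\to[0,1]$ vanish outside $I$ and within $n^{1/4}$ of its endpoints, equal $1$ at points of $I$ farther than $2n^{1/4}$ from them, and have increments $O(n^{-1/4})$. On $I$ we have $t_k=(-1)^k\tr(G_1G_2G_3)(k)$, which is real. Apply Corollary~\ref{cor:identity} to $q$. By \eqref{eq:amp} and Cauchy--Schwarz, the error $O(\delta^{14}|\xi_k|)$ and the insertion of $\chi_I$ together cost $O(\delta^3)$. Thus
\begin{equation}\label{eq:master}
\frac{\sqrt\Pi}{\sigma^{3/2}}\le2^{3/2}\gamma\,\Big|\sum_I\sum_k\chi_I(k)\,\xi_k\tr(G_1G_2G_3)(k)\Big|+O(\delta^3).
\end{equation}
We expand each $G_i$ into its three pieces.

\paragraph{Terms with a factor $G_i^{\rm err}$.} By \eqref{eq:amp}, Cauchy--Schwarz, Claim~\ref{claim:waves} and \eqref{eq:eps}, these contribute $O(\delta^3)$.

\paragraph{Other terms with a factor $G_i^0$.} Let $\tau(k)$ be the trace of such a product, multiplied by $e^{-3i\varphi k}$. Then $\sum_I\|\tau\|_{\ell^1(\mathbb Z)}\le1$. The spectrum of $\tau$ lies in $[-6\varphi-3\delta^3,\,-\varphi/2+2\delta^3]$ modulo $2\pi$. By \eqref{eq:bulk}, this interval is at distance at least $c\delta^2$ from $2\pi\mathbb Z$.

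Let $\nu$ be the sequence whose Fourier transform is a fixed smooth even bump, equal to $1$ at $0$ and rescaled to $[-\delta^3,\delta^3]$. Then
\[
\nu*\tau=0,\qquad\sum_j\nu_j=1,\qquad\sum_j|\nu_j|=O(1),\qquad\sum_{|j|>\delta^{-4}}|\nu_j|=O(n^{-2}).
\]
Put $w_k=\chi_I(k)\xi_ke^{3i\varphi k}$, and let $|j|\le\delta^{-4}$. For $k\in I$, property (ii) and \eqref{eq:bulk} give $|w_{k+j}-w_k|\le C\delta^{15}|\xi_k|$. For $k\notin I$ both values vanish. Since $|w_k|\le n$, we obtain from \eqref{eq:amp} that
\[
\sum_I\Big|\sum_kw_k\tau(k)\Big|=\sum_I\Big|\sum_k(w-\nu*w)_k\,\tau(k)\Big|\le C\delta^{15}\sum_I\sum_{k\in I}|\xi_k\tau(k)|+\frac Cn=O(\delta^4).
\]

\paragraph{The term $G_1^+G_2^+G_3^+$.} By the AM--GM inequality, $2^{3/2}|\tr(G_1^+G_2^+G_3^+)(k)|\le x_k^3$. Put $\underline x_k=\min\{x_j:|j-k|\le\delta^{-22}\}$. If $\chi_I(k)\ne0$, then these $j$ all lie in $I$, so property (iii) gives $|\xi_k|\underline x_k\le1+O(\delta)$. Hence
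\[
\chi_I(k)|\xi_k|x_k^3\le(1+O(\delta))x_k^2+C\delta^{-11}x_k(x_k-\underline x_k).
\]
Claim~\ref{claim:waves} gives $\sum_k(x_k-\underline x_k)^2\le C\delta^{-46}\epsilon_I^2$. Summing over $I$ and $k$, and using \eqref{eq:eps}, we get a total of at most $1+O(\delta)$.

\medskip
So the right side of \eqref{eq:master} is at most $\gamma+O(\delta)$. This proves \eqref{eq:goal}, and with it Theorems~\ref{thm:three} and~\ref{thm:main}.\qed

\section{Constructing test polynomials: Proof of Lemma~\ref{lem:construct}}\label{sec:construct}

We write down a holomorphic function $\Phi$ with the modulus that we want for $R$. We then place the zeros of $R$ according to the argument of $\Phi$.

\subsection{The model function}

Put $a_x=\sqrt{L^2-x^2}$, so that $a_\rho=a$, and put $y=\delta^{-20}/n$. For $\operatorname{Re}w>0$ define $\Phi=\Phi_0\Phi_1\Phi_2H^{-1/2}$, where
\begin{gather*}
\log\Phi_0(w)=\int_0^\rho\log(a_x+aw)\,dx-2\int_\rho^L\log(a_x+aw)\,dx,\\
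\Phi_1(w)=w^{1/2}(1+w)^{3/2},\qquad\Phi_2(w)=\Big(\frac{w}{(\delta+w)(1+\delta w)}\Big)^s,\\
H(w)=\delta+\sum_{j\in J}p_j\,\frac{1+u_j^2}2\Big(\frac1{w+y-iu_j}+\frac1{w+y+iu_j}\Big).
\end{gather*}
Each fraction in $H$ has positive real part. Comparing its derivatives with its real part gives
\begin{equation}\label{eq:H}
\operatorname{Re}H\ge\delta,\qquad|H'|\le|H|/y,\qquad|H''|\le2|H|/y^2 .
\end{equation}
At $w=iu$ with $u>0$ outside $[\delta/2,2/\delta]$, direct estimation gives the better bounds
\begin{equation}\label{eq:Hfar}
|H'/H|\le C\delta^{-3}/(1+u^2),\qquad|H''/H|\le C\delta^{-4}.
\end{equation}
Also $H(1)\le1+O(\delta)$, $\Phi_2(1)=1-O(\sqrt\delta)$, and
\begin{equation}\label{eq:Phi2}
|\Phi_2(iu)|=(1+\delta^2/u^2)^{-s/2}(1+\delta^2u^2)^{-s/2}.
\end{equation}
For real $k\ge K+1$, with $l=k+\rho$ and $u=u_k$, put
\[
\omega_k=\frac{2}{\pi(1+u^2)}\frac{du_k}{dk}=\frac{2l}{\pi a^2u(1+u^2)},\qquad
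W_k=\frac{|\Phi_2(iu)|}{\sqrt{\omega_k|H(iu)|}}.
\]

\begin{claim}\label{claim:modulus}
There is a number $0<\gamma\le1+O(\sqrt\delta)$ such that, for all real $k\ge K+1$,
\[
2|B[k]|\,\frac{|\Phi(iu_k)|}{\Phi(1)}=\gamma\,(2\sigma)^{3/2}\sqrt{d_k}\,W_k\exp\Big(O\Big(\frac1{k-K}+\frac1n\Big)\Big).
\]
\end{claim}

\begin{proof}
Put $E=E(k)=l^2-\rho^2$ and
\[
U(l)=\frac12\int_0^\rho\log|l^2-x^2|\,dx-\int_\rho^L\log|l^2-x^2|\,dx,
\]
so that $|\Phi_0(iu)|=e^{U(l)}$. By \eqref{eq:dk}, we have $\sqrt{d_k}/|B[k]|=\sqrt{l/\rho}\;Z(l)/Z(\rho)$, where
\[
Z(l)=\prod_{x\in\{1-\rho,2-\rho,\dots,\rho-1\}}|l^2-x^2|^{1/4}\ \prod_{j=1}^K|l^2-(\rho+j)^2|^{-1}.
\]
Apply the trapezoid rule to the first product and the midpoint rule to the second. This gives $Z(l)=E^{1/4}e^{U(l)}$, up to the error stated in the claim. Stirling's formula gives $Z(\rho)=(1+O(1/n))(\rho/\pi)^{1/4}e^{U(\rho)}$.

Next let $g(x)=\log|(a_x+a)/(a_x-a)|$. Differentiation shows that $g$ has the continuous primitive
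\[
\Gamma(x)=xg(x)+2a\arcsin\frac xL-\rho\log\Big|\frac{\rho a_x+xa}{\rho a_x-xa}\Big|,
\]
with $\Gamma(0)=0$, $\Gamma(\rho)=2ar-2\rho\log\sin r$ and $\Gamma(L)=\pi a$. Hence
\[
U(\rho)-\log\Phi_0(1)=\int_\rho^Lg-\frac12\int_0^\rho g=3\rho\log\sin r-\kappa a=\frac{3\rho}2\log\frac34+O(n\kappa^2).
\]
In the last step the terms linear in $\kappa$ cancel.

Finally, $|\Phi_1(iu)|/\Phi_1(1)=2^{-3/2}u^{1/2}(1+u^2)^{3/4}$ and $E=a^2(1+u^2)$. Multiplying these formulas, we find that, up to the stated error,
\[
2|B[k]|\,\frac{|\Phi_0\Phi_1(iu)|}{\Phi_0\Phi_1(1)}=\sqrt{\frac{d_k}{\omega_k}}\cdot\Big(\frac{\rho}{\pi a^2}\Big)^{3/4}\frac{e^{U(\rho)}}{\Phi_0(1)}.
\]
We have $a^2=(1+O(\kappa))\rho^2/3$, and \eqref{eq:sigma} says that $2\sigma=(1+O(1/n))\sqrt{3/(\pi\rho)}\,(3/4)^\rho$. So the factor following $\sqrt{d_k/\omega_k}$ is $(1+O(n^{-1/2}))(2\sigma)^{3/2}$. The claim follows with $\gamma=(1+O(n^{-1/2}))\sqrt{H(1)}/\Phi_2(1)$.
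\end{proof}

For $u>0$ let $N(u)=\frac1\pi\operatorname{Im}\log\Phi(iu)$, using the branch that is real on the positive real axis.

\begin{claim}\label{claim:argument}
We have $N(0+)>0$, $N(\infty)\le n/4$ and
\[
N'(u)\asymp n\,\frac{\min(u,1)+\kappa}{1+u^2}.
\]
On $[\delta^8,\delta^{-8}]$ we have $|N''|\le C\delta^{36}(N')^2$. For $k,k+1\in J$,
\[
\pi\big(N(u_{k+1})-N(u_k)\big)=\pi-3\varphi_k+O(\delta^{19}).
\]
\end{claim}

\begin{proof}
The limits are $N(0+)=\frac s2+\frac14$ and $N(\infty)=\frac\rho2-(L-\rho)+1-\frac s2$. Let $N_0$ be the contribution of $\Phi_0$ to $N$. Put $\zeta=au$, $l=\sqrt{L^2+\zeta^2}$ and $\varphi=\arctan(\frac\zeta l\tan r)$. Then
\[
\frac{\partial}{\partial l}\arctan\frac\zeta{a_x}=\frac l\zeta\,\frac{a_x}{l^2-x^2}=\frac{\partial}{\partial x}\Big(\frac l\zeta\arcsin\frac xL-\arctan\frac{x\zeta}{la_x}\Big).
\]
Consequently
\begin{equation}\label{eq:density}
\pi\frac{dN_0}{dl}=\pi-3\varphi+\kappa\frac l\zeta,\qquad
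\pi\frac{dN_0}{du}=a\Big(3(r-\varphi)\frac\zeta l+\kappa\Big(1-\frac\zeta l\Big)\Big).
\end{equation}
As $r-\varphi\asymp1-\zeta/l\asymp1/(1+u^2)$, the derivative $N_0'$ has the claimed order. Also $N_0''=O(n)$.

By \eqref{eq:H} and \eqref{eq:Hfar},
\[
|(N-N_0)'(u)|\le\frac{C\delta^{-3}}{1+u^2}+n\delta^{20}\,1_{[\delta/2,2/\delta]}(u).
\]
This is $o(N_0'(u))$ uniformly, since $n\kappa\ge n^{1/4}$. On $[\delta/2,2/\delta]$ we have $N'\ge cn\delta^2$ and $|N''|\le Cn^2\delta^{40}$. On the rest of $[\delta^8,\delta^{-8}]$ we have $N'\ge cn\delta^{16}$ and $|N''|\le Cn$. The last assertion follows from \eqref{eq:bulk}, \eqref{eq:density} and the bound on $(N-N_0)'$.
\end{proof}

\subsection{Placing the zeros}

Extend $N$ by $N(0)=N(0+)$, and by zero on the negative axis. Then $dN$ is a positive measure on $[0,\infty)$, and
\begin{equation}\label{eq:potential}
\log\frac{\Phi(w)}{\Phi(1)}=\int\log\frac{w^2+v^2}{1+v^2}\,dN(v).
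\end{equation}
Indeed, both sides are holomorphic in the right half-plane and vanish at $1$. Their imaginary parts are bounded and have the same boundary values.

For each integer $j\ge1$ with $j-\frac12<N(\infty)$, let $v_j=\min\{v\ge0:N(v)\ge j-\frac12\}$. Define
\[
R(E)=\prod_j\Big(1-\frac{E}{a^2(1+v_j^2)}\Big),\qquad q=BR.
\]

\begin{claim}\label{claim:zeros}
Let $u=u_k$. For real $k\ge K+1$ we have $|R[k]|\le(n+u)^C|\Phi(iu)|/\Phi(1)$. For $k\in J$,
\[
R[k]=(1+O(\delta^{14}))\,2\cos(\pi N(u))\,\frac{|\Phi(iu)|}{\Phi(1)}.
\]
\end{claim}

\begin{proof}
Put $\theta(t)=\lfloor t+\frac12\rfloor-t$ and $\phi(v)=\log|(v^2-u^2)/(1+v^2)|$. There are $\lfloor N(v)+\frac12\rfloor$ indices with $v_j\le v$. So $R[k]$ has the same sign as $\cos\pi N(u)$, and they vanish together. Suppose that they do not vanish. By \eqref{eq:potential},
\[
\Delta:=\log|R[k]|-\log\frac{|\Phi(iu)|}{\Phi(1)}=\sum_j\phi(v_j)-\int\phi\,dN=\int\phi\,d(\theta\circ N).
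\]

For the upper bound, replace the factor $|v-u|$ in $\phi$ by $\max(|v-u|,1/n)$. This can only increase the sum. It changes $\int\phi\,dN$ by $O(1)$, because $N'=O(n)$ and $u>1/n$. The modified function tends to zero at infinity and has total variation $O(\log(n+u))$. Integrating by parts gives $\Delta\le C\log(n+u)$.

Now let $k\in J$. We have $\Delta=-\,\mathrm{p.v.}\int_0^\infty\theta(N(v))\phi'(v)\,dv$. The range outside $[\delta^8,\delta^{-8}]$ contributes $O(\delta^{14})$, on estimating $|\phi'|$ directly. In the remaining range substitute $v=V(t)$, where $V$ is the inverse of $N$. Put $t_0=N(u)$ and $\widetilde\phi=\phi\circ V$. By Claim~\ref{claim:argument}, in this range
\[
|V''|\le C\delta^{36}V',\qquad c/n\le V'\le C\delta^{-16}/n,
\]
and $V'\le C\delta^{-2}/n$ when $v\in[\delta/2,2/\delta]$.

For $|t-t_0|\le\delta^{-16}$ these bounds give $\widetilde\phi'(t)=1/(t-t_0)+O(\delta^{36})$. For $|t-t_0|>\delta^{-16}$ we have $|v-u|\ge c\delta^{-16}/n$, and we integrate by parts against a bounded primitive of $\theta$. The boundary terms are $O(\delta^{14})$, and so is
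\[
\int|\widetilde\phi''|\,dt\le\int\frac{|\phi''|}{N'}\,dv+C\delta^{36}\int|\phi'|\,dv .
\]
Therefore
\[
\Delta=-\,\mathrm{p.v.}\int_{\mathbb R}\frac{\theta(t)}{t-t_0}\,dt+O(\delta^{14})=\log|2\cos\pi t_0|+O(\delta^{14}).
\]
The last equality follows from $\theta(t)=\sum_{j\ge1}(-1)^j\sin(2\pi jt)/(\pi j)$.
\end{proof}

\subsection{Finishing the proof}

For $k\in J$ put $\xi_k=W_k\exp(-i\pi(k-K-N(u_k)))$. The sign of $B[k]$ is $(-1)^K$. So Claims~\ref{claim:modulus} and~\ref{claim:zeros} give the required formula for $(-1)^kq[k]$.

For all real $k\ge K+1$, the same claims give
\[
|q[k]|\le(n+u_k)^C\sigma^{3/2}\sqrt{d_k}\,|\Phi_2(iu_k)|.
\]
Recall that $s$ is a positive power of $n$, and that $u_k\asymp k/n$ for $k\ge n$. By \eqref{eq:Phi2}, this proves \eqref{eq:T1} and the bound outside $J'$.

Fix $k\in J$ and write $u'=du_k/dk$. By \eqref{eq:bulk}, $c\delta^{-19}\le y/u'\le C\delta^{-20}$ and $\omega_k\ge c\delta^2/n$. We have
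\[
|\xi_k|^{-2}\ge\omega_k\operatorname{Re}H(iu_k)\ge\delta\omega_k+\frac1\pi\sum_jp_j\,\frac{1+u_j^2}{1+u_k^2}\cdot\frac{u'y}{y^2+(u_j-u_k)^2}.
\]
The first term and the term $j=k$ give (i), and hence also \eqref{eq:T2}. For $|j-k|\le\delta^{-22}$ we have $u_j-u_k=(1+O(\delta))(j-k)u'$. So the coefficients of these $p_j$ form a Riemann sum for the Poisson kernel, with total $1+O(\delta)$. This gives (iii). Finally, $\log W_{k+1}-\log W_k=O(\delta^{19})$ by \eqref{eq:bulk} and \eqref{eq:H}. Together with Claim~\ref{claim:argument}, this gives (ii).\qed

\section{Weights with several rows: Proof of Lemma~\ref{lem:extend}}\label{sec:extend}

\subsection{Capelli products}

For a polynomial $P$ with no negative zeros, define
\[
C_P(\lambda)=\prod_{i=1}^mP(l_i^2-\rho^2)\Big/\prod_{i=2}^mP(\rho_i^2-\rho^2).
\]
This is a symmetric polynomial in the $l_i^2$. It is multiplicative in $P$, and $C_P(k)=P[k]$.

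We use Frobenius coordinates. Let $f$ be the number of $i$ with $\lambda_i\ge i$, and let $\lambda'$ be the conjugate partition. For $i\le f$ put $k_i=\lambda_i-i+1\ge1$ and $b_i=\lambda_i'-i\in[0,m-1]$. Both sequences are strictly decreasing, and $b_1\ge1$ if $\lambda$ has more than one row. The set $\{l_i\}$ is obtained from $\{\rho_i\}$ by deleting the numbers $\rho-b_i$ and inserting the numbers $\rho+k_i$. So if $P(0)\in\{0,1\}$, then
\begin{equation}\label{eq:capelli}
|C_P(\lambda)|\le\prod_{i\le f}|P[k_i]|\Big/\prod_{i:\,b_i\ge1}|P[-b_i]|.
\end{equation}

Now let $P$ be $q$ or $q^*$. We cannot simply take $Q=C_P$, because it grows too quickly when many rows are long. We keep a small part of it unchanged and truncate the rest.

Let $0<\eta<1/160$ be an absolute constant, to be fixed in Claim~\ref{claim:many}, and put $K_0=\lfloor\eta n\rfloor$. Write $P=B_0S$, where $B_0$ is the product of the factors $1-E/E(j)$ with $j\le K_0$. In the case $P=q^*$, the first of these factors is replaced by $E/E(1)$. Then $S(0)=1$, $\deg S\le2n$, and all zeros of $S$ are at least $\eta n^2/2$. From the factorization $1-E(k)/E(j)=(1-k/j)(1+k/(j+2\rho))$ we get
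\begin{equation}\label{eq:legs}
|P[-b]|\ge|B_0[-b]|\ge|B_0[-1]|\ge cn\quad(1\le b\le m-1),\qquad|P[1]|\le|B_0[1]|\le1.
\end{equation}
We also get, for $K_0<k\le yn$,
\begin{equation}\label{eq:B0}
|B_0[k]|\le\prod_{j\le K_0}\frac{E(k)}{E(j)}\le\mathcal B(y):=\Big(\frac{10\,y(1+y)}\eta\Big)^{K_0}.
\end{equation}
If some $k_i$ lies in $[2,K_0]$, then $C_{B_0}(\lambda)=C_P(\lambda)=0$. Our polynomial $Q$ will be a multiple of $C_{B_0}$, so we exclude these $\lambda$ from now on. Thus $k_i>K_0$ for $i\le f'$, where either $f'=f$, or $f'=f-1$ and $k_f=1$.

\subsection{Bounding dimensions}

\begin{claim}\label{claim:few}
If $f\le s/2$, then $\sqrt{d_\lambda}\ge n^{-3f^2}\prod_{i\le f}D_{k_i}$.
\end{claim}

\begin{proof}
Let $W(x)=\prod_{i:\rho_i\ne x}|x^2-\rho_i^2|$, multiplied by $x$ if $n$ is odd. With $x_i=\rho+k_i$ and $h_i=\rho-b_i$, Weyl's formula becomes
\[
d_\lambda=\prod_{i\le f}\frac{W(x_i)}{W(h_i)}\cdot\frac{\prod_{i<j\le f}|x_i^2-x_j^2|\,|h_i^2-h_j^2|}{\prod_{i,j\le f}(x_i^2-h_j^2)}.
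\]
Here $W(h_i)=\frac12(\rho-h_i)!\,(\rho+h_i)!$, without the factor $\frac12$ if $h_i=0$. So $W(h_i)\le W(\rho)$. The one-row case shows that $W(x_i)/W(\rho)\ge d_{k_i}$. Hence $d_\lambda\ge\prod_id_{k_i}x_i^{-2f}$, and it remains to note that $x_i\le n^3\max(1,k_i/n^2)$.
\end{proof}

\begin{claim}\label{claim:many}
Put $y_i=\lambda_i/n$. If $\eta$ is small enough, then
\[
d_\lambda\ge\prod_i(1+y_i)^{n/5}\qquad\text{and}\qquad d_\lambda^{1/8}\ge\prod_{i\le f'}\mathcal B(y_i).
\]
\end{claim}

\begin{proof}
Every factor in Weyl's formula is at least $1$. The first bound follows from $(l_i+l_j)/(\rho_i+\rho_j)\ge\sqrt{(1+y_i)(1+y_j)}$.

For $i\le f'$ we have $y_i\ge\eta$ and $\lambda_i\ge f+K_0-1$. For $j>f$ we have $\lambda_j\le f$. So for $i\le f'$,
\[
\prod_{j>f}\frac{l_i-l_j}{\rho_i-\rho_j}\ge\prod_{j=f+1}^m\frac{j+K_0-1}j=\prod_{t=1}^{K_0-1}\frac{m+t}{f+t}\ge\Big(\frac m{\lambda_i}\Big)^{K_0-1}.
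\]
It therefore suffices to have, for all $y\ge\eta$,
\[
8\eta\log\frac{10\,y(1+y)}\eta\le\frac15\log(1+y)+\frac\eta2\log^+\frac1{3y}.
\]
Take a large absolute constant $C_1$, and then take $\eta$ small. If $y\ge C_1\eta$, the first term on the right suffices. If $y\le C_1\eta$, the left side is $O(\eta)$ and the second term suffices.
\end{proof}

\begin{claim}\label{claim:row}
There is an absolute constant $c_1>0$ such that, for all integers $k>K_0$,
\[
|B_0[k]|\max_{0\le x\le k}|S[x]|\le e^{-c_1n}D_k.
\]
\end{claim}

\begin{proof}
Suppose first that $k\le K+1$. For $x\le k$, the factors of $R[x]$ and the factors $1-E(x)/E(j)$ with $j>k$ have modulus at most $1$. So the left side is at most
\[
\prod_{j\le k}\frac{E(k)}{E(j)}\le(1.08\,e)^k\le3^k.
\]
On the other hand, $D_k\ge(n/k)^{k/2}\ge3.5^k$.

For real $k\ge K+1$, we have $d\log D_k/d\log k\ge n/40$ by \eqref{eq:dk}, whereas $d\log|B_0[k]|/d\log k\le4K_0$. So $|B_0[k]|/D_k$ is decreasing there. For $x\le K+1$, this reduces us to the case $k=K+1$. For $K+1\le x\le k$, it gives
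$|B_0[k]S[x]|/D_k\le|P[x]|/D_x\le2\sigma^{7/5}$
by \eqref{eq:T1}.
\end{proof}

\subsection{The truncation}

Consider
\[
\Psi_\lambda(t)=\prod_{i=1}^m\frac{S(t(l_i^2-\rho^2))}{S(t(\rho_i^2-\rho^2))}=\prod_{i\le f}\frac{S(tE(k_i))}{S(tE(-b_i))},
\]
so that $\Psi_\lambda(1)=C_S(\lambda)$. Let $\Omega$ be the interior of an ellipse with foci $0$ and $1$. We choose it independently of $n$, and so thin that the following two statements hold.
\begin{itemize}
\item A polynomial of degree at most $2n$ that is bounded by $1$ on $[0,1]$ is bounded by $e^{c_1n/2}$ on $\Omega$. This is Bernstein's inequality for ellipses.
\item We have $|S(tE)|\ge e^{-c_1n/2}$ for $t\in\Omega$ and $-\rho^2\le E\le0$. Indeed, each linear factor has real part at least $1-\eta^{-1}\max(0,-\operatorname{Re}t)$.
\end{itemize}
By \eqref{eq:capelli}, \eqref{eq:legs} and Claim~\ref{claim:row},
\begin{equation}\label{eq:sup}
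|C_{B_0}(\lambda)|\,\sup_\Omega|\Psi_\lambda|\le e^{c_1n}\prod_{i\le f}D_{k_i}.
\end{equation}

Let $\tau$ map the unit disc conformally onto $\Omega$, with $\tau(0)=0$, and put $T=\lfloor ns^{1/3}\rfloor$. Let $\Psi^{\le T}(\lambda)$ be the Taylor polynomial of degree $T$ of $\Psi_\lambda\circ\tau$ at $0$, evaluated at $\tau^{-1}(1)$. Each Taylor coefficient is a symmetric polynomial in the $l_i^2$. Hence so is
\[
Q(\lambda)=C_{B_0}(\lambda)\,\Psi^{\le T}(\lambda).
\]

\paragraph{The case $f\le s/2$.} Since $T/n\to\infty$, Cauchy's estimates, \eqref{eq:sup} and Claim~\ref{claim:few} give
\[
|Q(\lambda)-C_P(\lambda)|\le Ce^{-cT}e^{c_1n}n^{3f^2}\sqrt{d_\lambda}\le\sigma^2\sqrt{d_\lambda}.
\]
This proves the lemma for weights with at most one row. Suppose that $\lambda$ has more than one row and $C_P(\lambda)\ne0$. Then each $k_i$ equals $1$ or exceeds $K$.

If $k_1=1$, then $\lambda$ is a single column of length at least $2$, so $l_1=\rho+1$ and $l_2=\rho$. As $P[1]P[0]=0$, this case does not occur.

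If exactly one $k_i$ exceeds $K$, then $\lambda_2\le2$. Weyl's formula increases when a dominant weight is added, so $d_\lambda\ge d_{k_1-2}\ge c\,d_{k_1}$. By \eqref{eq:capelli}, \eqref{eq:legs} and \eqref{eq:T2},
\[
|C_P(\lambda)|\le C|q[k_1]|/n\le Cn^{-0.49}\sigma^{3/2}\sqrt{d_\lambda}.
\]

If at least two $k_i$ exceed $K$, then \eqref{eq:T1} and Claim~\ref{claim:few} give
\[
|C_P(\lambda)|\le4\sigma^{14/5}n^{3f^2}\sqrt{d_\lambda}\le\sigma^2\sqrt{d_\lambda}.
\]

\paragraph{The case $f>s/2$.} Put $j_0=\lfloor\sqrt s\rfloor$, $\Lambda=l_{j_0}\ge\rho$ and $\Xi=\prod_{i\le j_0}l_i/\Lambda\ge1$. Let $\tilde\lambda$ be the partition with parts $\tilde\lambda_i=\min(\lambda_i,\lambda_{j_0})$. It has the same values of $f$ and $f'$ as $\lambda$.

For $|t|\le1/(n\Lambda^2)$, consider the first formula for $\Psi_\lambda$. The denominators and the numerators with $i>j_0$ together contribute $e^{O(1)}$. Each remaining numerator is at most $(2l_i^2/\Lambda^2)^{\deg S}$. Cauchy's estimates on a circle of radius $c/(n\Lambda^2)$ therefore give
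\[
|\Psi^{\le T}(\lambda)|\le e^{O(nj_0)}\Lambda^{CT}\,\Xi^{2\deg S}.
\]
By \eqref{eq:capelli}, \eqref{eq:legs}, \eqref{eq:B0} and Claim~\ref{claim:many} applied to $\tilde\lambda$,
\[
|C_{B_0}(\lambda)|\le\prod_{i\le f'}\mathcal B(y_i)\le e^{O(nj_0)}\,\Xi^{2K_0}\,d_{\tilde\lambda}^{1/8}.
\]
No factor in Weyl's formula decreases on passing from $\tilde\lambda$ to $\lambda$. For $i\le j_0<j$, the quantity $l_i^2-l_j^2$ is multiplied by at least $(l_i/2\Lambda)^2$. Hence
\[
d_\lambda\ge e^{-O(nj_0)}\,\Xi^{\,n-1-2j_0}\,d_{\tilde\lambda}.
\]
Letting $k\to\infty$ in \eqref{eq:T1} shows that $4(K_0+\deg S)=4\deg P\le n-2-s$. So the powers of $\Xi$ are in our favour, and
\[
\frac{|Q(\lambda)|}{\sqrt{d_\lambda}}\le e^{O(nj_0)}\Lambda^{CT}d_{\tilde\lambda}^{-3/8}.
\]
Finally, Claim~\ref{claim:many} gives $\log d_{\tilde\lambda}\ge c\,ns+c\,nj_0\log(1+y_{j_0})$, while $\Lambda\le n(1+y_{j_0})$. Thus $nj_0+T\log\Lambda=o(\log d_{\tilde\lambda})$ uniformly in $\lambda$, and
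\[
|Q(\lambda)|/\sqrt{d_\lambda}\le d_{\tilde\lambda}^{-1/4}\le\sigma^2.
\]
This completes the proof of Lemma~\ref{lem:extend}.\qed

\end{document}
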